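\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ls}{\mathcal{L}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\title[Gaussian bounds and Gromov hyperbolicity]{Gaussian heat kernel bounds and asymptotics\\ on Gromov hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
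We prove that a manifold with bounded geometry and a spectral gap is Gromov hyperbolic if and only if the heat kernels of its uniformly elliptic operators obey two-sided bounds of Aronson type, given by the Green function times a one-dimensional Gaussian. On every Cartan--Hadamard manifold with pinched negative curvature we also find the asymptotics of the heat kernel and of its derivatives at large distance, uniformly down to time zero. No symmetry is assumed. As an application, we decide which maximal functions of the time derivatives of the heat semigroup are of weak type $(1,1)$.
\end{abstract}
\maketitle

\section{Introduction}

This paper determines the size of the heat kernel $h_t$ on negatively curved manifolds which have no symmetry. On real hyperbolic spaces, Damek--Ricci spaces and symmetric spaces of noncompact type, sharp bounds go back to~\cite{DM,ADY,AJ}. On Damek--Ricci spaces, Bruno and Santagati~\cite{BS} obtained optimal bounds and asymptotics for the derivatives of $h_t$. All these results rest on spherical analysis. In variable curvature, the general upper and lower bounds differ by a factor which is exponential in $t$, even in the region where the heat is concentrated.

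For spaces of polynomial growth the corresponding problem has a complete answer. Aronson's Gaussian bounds~\cite{Ar} hold for all uniformly elliptic operators on $\R^n$, and by the theorem of Grigor'yan and Saloff-Coste such bounds are equivalent to volume doubling together with the Poincar\'e inequality; see~\cite{SC2}. We give a counterpart for manifolds with a spectral gap. The volume factor is replaced by the Green function, and the geometric condition turns out to be Gromov hyperbolicity.

Let us fix the setting and state the results.

\subsection{Elliptic operators. Preliminaries}

Throughout, $M$ is a complete connected Riemannian manifold of dimension $n\geq2$ with \emph{bounded geometry}, that is, bounded sectional curvature and positive injectivity radius. We assume that $M$ has a \emph{spectral gap}: the bottom $b_0$ of the $L^2$-spectrum of $-\Delta=-\Div\nabla$ is positive. We write $r=d(x,y)$ for the distance, and
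\[
(x|y)_z=\tfrac12\big(d(x,z)+d(z,y)-d(x,y)\big).
\]
The manifold is \emph{Gromov hyperbolic} if $(x|y)_w\geq\min\{(x|z)_w,(z|y)_w\}-\delta$ for some $\delta$ and all $x,y,z,w$. We call $M$ \emph{pinched} if it is simply connected and its curvature lies between two negative constants. Pinched manifolds are Gromov hyperbolic and satisfy our standing assumptions, and the same is true of Damek--Ricci spaces.

A \emph{$\Lambda$-elliptic operator} is one of the form
\[
\Ls=-\rho^{-1}\Div(A\nabla),\qquad \Lambda^{-1}\leq A\leq\Lambda,\quad\Lambda^{-1}\leq\rho\leq\Lambda,
\]
where $A$ is a smooth field of symmetric endomorphisms and $\rho$ is a smooth function. No constant will depend on the derivatives of $A$ or $\rho$. The operator $\Ls$ is self-adjoint with respect to $\mu=\rho\vol$, and the bottom of its spectrum is some $b\geq\Lambda^{-2}b_0$. We set $\Gamma(f,f')=\rho^{-1}\langle A\nabla f,\nabla f'\rangle$, extended bilinearly to complex functions. Let $h_t$ be the kernel of $\e^{-t\Ls}$ with respect to $\mu$, and let
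\[
G_s(x,y)=\int_0^\infty\e^{-st}h_t(x,y)\,dt,\qquad \operatorname{Re}s>-b.
\]
The Green function $G=G_0$ does not depend on $\rho$.

The letters $c,C$ and the symbols $\lesssim,\asymp,O(\cdot)$ refer to positive constants. These may depend on $M$, on $\Lambda$, on fixed radii and orders of differentiation, and on a lower bound for $s+b$. They depend on an upper bound for $s$ only when $s$ is said to lie in a compact interval.

We use freely the local theory of divergence form equations, namely the Caccioppoli, mean value and Harnack inequalities and the bounds for Green functions of small balls~\cite{SC1,LSW}. We also need the following rough bounds, see~\cite{SC1,Gr,Da}: for $j\in\N$ and $b'<b$,
\begin{equation}\label{rough}
|\partial_t^jh_t|\lesssim\min(t,1)^{-\frac n2-j}\,\e^{-b't-cr^2/t},\qquad h_t\gtrsim\min(t,1)^{-\frac n2}\,\e^{-Ct-Cr^2/t},
\end{equation}
with constants depending also on $b-b'$. Let $s$ lie in a compact subinterval of $(-b,\infty)$, and put $g_s=\min(G_s,1)$. Then $G_s\asymp g_s$ for $r\geq1$, the integrals of $G_s(x,\cdot)$ over unit balls are bounded, and
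\begin{equation}\label{green}
\e^{-Cr}\lesssim g_s\lesssim\e^{-cr},\qquad g_s(x,z)g_s(z,y)\lesssim g_s(x,y),\qquad\int_Mg_s(x,\cdot)^2\,d\mu\lesssim1.
\end{equation}
The first bound follows from~\eqref{rough}, and the second from Harnack's inequality and the minimality of $G_s$. The third holds because $g_s(x,\cdot)\lesssim(\Ls+s)^{-1}\mathbf 1_{B(x,1)}$.

Finally, we recall \emph{Ancona's inequality}~\cite{A1,A2}; see~\cite{KL} for the uniformity of the constants. If $M$ is Gromov hyperbolic and $s$ lies in a compact subinterval of $(-b,\infty)$, then for each fixed $D$
\begin{equation}\label{ancona}
g_s(x,y)\asymp g_s(x,z)\,g_s(z,y)\qquad\text{whenever }(x|y)_z\leq D.
\end{equation}

\subsection{The mean travel time. Main results}

For $x\neq y$ and $s>-b$, let $T$ be a random variable on $(0,\infty)$ with density $\e^{-st}h_t(x,y)/G_s(x,y)$. Its mean and variance are
\[
m_s(x,y)=-\partial_s\log G_s(x,y),\qquad\sigma_s^2(x,y)=\partial_s^2\log G_s(x,y).
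\]
In particular, by the resolvent identity,
\begin{equation}\label{mean}
m(x,y):=m_0(x,y)=\frac1{G(x,y)}\int_MG(x,z)\,G(z,y)\,d\mu(z).
\end{equation}
This is the mean lifetime of the diffusion conditioned to travel from $x$ to $y$. As we shall see, $m\asymp r$ for $r\geq1$.

\begin{theorem}\label{teo:main}
Let $M$ have bounded geometry and a spectral gap. The following are equivalent.
\begin{itemize}
\item[(1)] $M$ is Gromov hyperbolic.
\item[(2)] For every $\Lambda$ there is $C$ such that, for all $\Lambda$-elliptic operators, all $t>0$ and all $x,y$ with $d(x,y)\geq1$,
\[
\frac{G(x,y)}{C\sqrt t}\,\e^{-C\frac{(t-m(x,y))^2}{t}}\leq h_t(x,y)\leq\frac{C\,G(x,y)}{\sqrt t}\,\e^{-\frac{(t-m(x,y))^2}{Ct}}.
\]
\item[(3)] Statement {\rm(2)} holds with the lower bound omitted.
\end{itemize}
\end{theorem}

The lower bound comes from an asymptotic formula with the exact exponent. Put
\[
k=k(s)=\max(1,s)^{1/2}.
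\]
As $s$ increases to infinity, $m_s(x,y)$ decreases strictly to $0$. Thus each $t\in(0,m_{s_0}]$ equals $m_s$ for exactly one $s\geq s_0$, namely the one that minimizes $\e^{st}G_s$.

\begin{theorem}\label{teo:asym}
Suppose $s_0>-b$, and assume that either
\begin{itemize}
\item[(A)] $M$ is Gromov hyperbolic, $\Ls$ is $\Lambda$-elliptic and $I=[s_0,s_1]$ is compact; or
\item[(B)] $M$ is pinched, $\Ls=-\Delta$ and $I=[s_0,\infty)$.
\end{itemize}
There is $R$ such that, if $r\geq R$, $s\in I$ and $t=m_s(x,y)$, then $k\asymp r/t$, $\sigma_s^2\asymp t^3/r^2$, and for all $j\in\N$
\begin{equation}\label{asym}
\partial_t^j\nabla_x^lh_t(x,y)=\frac{\e^{st}}{\sqrt{2\pi}\,\sigma_s(x,y)}\bigg[s^j\,\nabla_x^lG_s(x,y)+O\bigg(\frac{k^{2j+l}}{r}\bigg)G_s(x,y)\bigg].
\end{equation}
Here $l=0$ in general. If $\Ls=-\Delta$ one may take $l=1$, and every $l$ if in addition all covariant derivatives of the curvature are bounded.
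\end{theorem}

We add some comments on these statements and on earlier work.

\begin{itemize}
\item[(i)] On three-dimensional hyperbolic space, $m=r/2$ and
\[
h_t=(4\pi)^{-1/2}\,r\,t^{-3/2}\,G\,\e^{-(t-m)^2/t}.
\]
Theorem~\ref{teo:main} says that this picture survives all bounded perturbations. It determines $h_t$ up to a constant factor when $|t-m|\lesssim\sqrt t$. As far as we know, this is new even for elliptic operators on the hyperbolic plane.

\item[(ii)] In case (B), Theorem~\ref{teo:asym} gives $h_t\asymp r\,t^{-3/2}\min_s\e^{st}G_s$ for large $r$ and all $0<t\leq m_{s_0}$. It is an analogue in variable curvature of the asymptotics in~\cite[Theorem 1.1(3)]{BS}, where the time derivatives are treated for fixed $t$.

\item[(iii)] The closest results in variable curvature are those of Chen and Hassell~\cite{CH} on asymptotically hyperbolic manifolds, and those of Ledrappier~\cite{Le} and Ledrappier and Lim~\cite{LL} on universal covers of compact manifolds. The last two are, respectively, a central limit theorem and the asymptotics of $h_t(x,y)$ for fixed $x,y$. Formula~\eqref{asym} has the shape of Daniels's saddle-point approximation~\cite{Dan}, which Lalley~\cite{La} established for nearest-neighbor walks on homogeneous trees. On the real line, Gaussian bounds centered by a corrector are due to Nadin~\cite{N}; see also~\cite{DG} for walks on a strip. A different probabilistic characterization of hyperbolicity, for groups, is in~\cite{GP}.

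\item[(iv)] For $t>m_{s_0}$ we obtain only the bounds of Theorem~\ref{teo:main}, which in that range are less precise than those known on the model spaces. Some restriction is necessary, since~\eqref{asym} can fail as $s\to-b$; see Remark~\ref{rem:opt}. Symmetric spaces of higher rank are not Gromov hyperbolic, so (2) fails there, although their Laplace--Beltrami operator is well understood~\cite{AJ}.
\end{itemize}

The paper is organized as follows. Section~\ref{sec:res} shows, without hyperbolicity, that the characteristic function of $T$ decays like that of a sum of $r$ independent variables. Section~\ref{sec:der} bounds the cumulants of $T$ by means of a Poisson equation. In Section~\ref{sec:asym} we deduce Theorem~\ref{teo:asym} and the implication (1)$\Rightarrow$(2). Section~\ref{sec:nec} proves (3)$\Rightarrow$(1), and Section~\ref{sec:app} contains two applications.

\section{The resolvent off the real axis}\label{sec:res}

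In this section $M$ need not be hyperbolic. Until the end of Section~\ref{sec:asym} we fix $y$, regard all quantities as functions of $x$, and write $u=G_s(\cdot,y)$ and $\Omega_R=\{r\geq R\}$. On $M\setminus\{y\}$ define
\begin{align*}
Lf&=-u^{-1}(\Ls+s)(uf)=(\rho u^2)^{-1}\Div(u^2A\nabla f),\\
Zq(w)&=\int_M\frac{G_s(w,v)\,G_s(v,y)}{G_s(w,y)}\,q(v)\,d\mu(v).
\end{align*}
Then $LZq=-q$ and $Z1=m_s$. The characteristic function of $k^{3/2}T$ is
\[
F_\xi=G_{s-i\theta}(\cdot,y)/u,\qquad\theta=k^{3/2}\xi,\quad\xi\in\R.
\]
It satisfies $|F_\xi|\leq1$ and $LF_\xi=-i\theta F_\xi$.

\begin{lemma}\label{lem:decay}
Uniformly in $s\geq s_0>-b$, for $r\geq2$,
\[
|F_\xi|^2\leq(1+c\xi^2)^{-r},\qquad m_s\gtrsim r/k,\qquad\sigma_s^2\gtrsim r/k^3.
\]
\end{lemma}

\begin{proof}
Let $\eps=\eps_0/k$, where $\eps_0\leq1/4$ is so small that normal coordinates are uniformly bi-Lipschitz on balls of radius $2\eps_0$. Take $w\in\Omega_1$ and $B=B(w,\eps)$. Since $|s|\eps^2\lesssim1$, Harnack's inequality gives $u\asymp u(w)$ on $B$. Hence $L$ is a uniformly elliptic operator in divergence form on $B$. The lower bound for its Green function yields
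\begin{equation}\label{gain}
\max_{\overline B}f-f(w)\gtrsim\eps^2\avg_{B/2}Lf\qquad\text{if }Lf\geq0\text{ on }B.
\end{equation}
With $f=-m_s$ we find $w'\in\overline B$ such that $m_s(w')\leq m_s(w)-c\eps^2$. Starting from $x$, this step can be taken at least $(r-1)/\eps\geq kr$ times. As $m_s\geq0$, we get $m_s(x)\gtrsim r/k$.

Now let $F=F_\xi$ and $f=|F|^2$, so that $Lf=2\Gamma(F,\overline F)\geq0$. Take a cutoff $\chi$ equal to $1$ on $B/4$, supported in $B/2$, with $|\nabla\chi|\lesssim1/\eps$. Integrate $LF=-i\theta F$ against $\chi^2\overline Fu^2\,d\mu$ and take imaginary parts:
\[
|\theta|\int\chi^2f\,u^2\,d\mu\leq2\int\chi\,|F|\,|\Gamma(F,\chi)|\,u^2\,d\mu.
\]
By the mean value inequality for subsolutions and Cauchy--Schwarz,
\[
\theta^2f(w)\lesssim\theta^2\avg_{B/4}f\lesssim\eps^{-2}\avg_{B/2}Lf.
\]
Thus~\eqref{gain} provides $w'\in\overline B$ with $f(w')\geq(1+c\theta^2\eps^4)f(w)$. Iterating as before and using $f\leq1$, we obtain
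\[
f(x)\leq(1+c\xi^2/k)^{-kr}\leq(1+c\xi^2)^{-r}.
\]
The bound for $\sigma_s$ follows, because $|F_\xi|^2=1-k^3\sigma_s^2\xi^2+o(\xi^2)$ as $\xi\to0$.
\end{proof}

Since $2\pi h_t=\int_\R\e^{(s-i\theta)t}G_{s-i\theta}\,d\theta$, the lemma has the following consequence. For $s$ in a compact subinterval of $(-b,\infty)$, $t>0$ and $r\geq j+2$,
\begin{equation}\label{chernoff}
|\partial_t^jh_t|\lesssim r^{-1/2}\big(|s|+r^{-1/2}\big)^j\,\e^{st}G_s.
\end{equation}

We shall also need a maximum principle. Let $\delta=(s+b)/2$ and
\[
V=\E\,\e^{\delta T}=G_{s-\delta}(\cdot,y)/u.
\]
Then $LV=-\delta V$. By Jensen's inequality, Lemma~\ref{lem:decay} and~\eqref{green}, $\e^{cr}\leq V\leq\e^{Cr}$ on $\Omega_2$, where now $c$ and $C$ depend on $s$. The upper bound shows that every moment of $T$, and so every cumulant, grows at most polynomially in $r$.

\begin{lemma}\label{lem:max}
Suppose $R\geq2$. Let $f$ be real, continuous and of polynomial growth on $\Omega_R$, and smooth on $\{r>R\}$. Let $q\geq0$ vanish off $\Omega_R$, with $q$ and $Zq$ locally bounded on $\Omega_R$. If $Lf\geq-q$ on $\{r>R\}$, then $f\leq\max_{r=R}f+Zq$ on $\Omega_R$.
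\end{lemma}

\begin{proof}
For $\eps>0$, the function $f-\max_{r=R}f-Zq-\eps V$ is a continuous weak subsolution of $L$. It is negative on $\{r=R\}$ and outside a compact set, hence nonpositive on $\Omega_R$. Let $\eps\to0$.
\end{proof}

\section{Spectral derivatives of the Green function}\label{sec:der}

Our goal here is to estimate the cumulants of $k^{3/2}T$, that is,
\[
\kappa_j=(-k^{3/2})^j\,\partial_s^j\log G_s(\cdot,y).
\]
We distinguish two regimes. In the \emph{bounded regime} we assume (A). In the \emph{large regime} $M$ is pinched, $\Ls=-\Delta$, and $s=k^2$ exceeds a constant, which we enlarge finitely many times. Together they cover (A) and (B). For a function $q$ on $\Omega_R$ we set, respectively,
\[
[q]_R=\sup_{w\in M}\int_{B(w,1)\cap\Omega_R}G_s(w,v)\,|q(v)|\,d\mu(v)\qquad\text{and}\qquad[q]_R=k^{-1}\sup_{\Omega_R}|q|.
\]
The main point is that solutions of $Lf=q$ may grow linearly, but have bounded increments.

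\begin{proposition}\label{prop:key}
Fix $R\geq3$. The following holds in both regimes.
\begin{itemize}
\item[i)] $\E\exp\big(c\,k^{3/2}|T-\frac r{2k}|\big)\lesssim1$ for $1\leq r\leq R$.
\item[ii)] $Z(|q|\mathbf 1_{\Omega_R})\lesssim[q]_R\,r$ on $\Omega_R$.
\item[iii)] Let $f$ be real, smooth and of polynomial growth on $\Omega_R$, with $|f|\leq1$ on $\{r=R\}$ and $[Lf]_R\leq1$. Then $|f|\lesssim r$ on $\Omega_R$, $[\Gamma(f,f)]_{R+5}\lesssim1$, and $|f(w)-f(w')|\lesssim1$ for $w\in\Omega_{R+5}$ and $d(w,w')\leq1/k$.
\end{itemize}
In the large regime, moreover,
\begin{equation}\label{drift}
\nabla\log u=-k\nabla r+O(\sqrt k),\qquad Lr=-2k+O(\sqrt k)\qquad\text{on }\Omega_3.
\end{equation}
\end{proposition}

Before proving it, we derive the bounds we are after.

\begin{proposition}\label{prop:cum}
There is $R$ such that, in both regimes and on $\Omega_R$,
\[
m_s\asymp r/k,\qquad\Big|m_s-\frac r{2k}\Big|\lesssim rk^{-3/2},\qquad\kappa_2\asymp r,\qquad|\kappa_3|+|\kappa_4|\lesssim r.
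\]
For $1\leq j\leq4$ we also have $[\Gamma(\kappa_j,\kappa_j)]_R\lesssim1$, and $|\kappa_j(w)-\kappa_j(w')|\lesssim1$ if $w\in\Omega_R$ and $d(w,w')\leq1/k$.
\end{proposition}

\begin{proof}
Differentiating $-\Ls\log u+\Gamma(\log u,\log u)=s$ with respect to $s$ gives
\begin{equation}\label{rec}
L\kappa_1=-k^{3/2},\qquad L\kappa_j=-\sum_{i=1}^{j-1}\binom ji\Gamma(\kappa_i,\kappa_{j-i}),\quad j\geq2.
\end{equation}
By Proposition~\ref{prop:key} i), the functions $\kappa_1-\frac12\sqrt k\,r$, $\kappa_2$, $\kappa_3$ and $\kappa_4$ are $O(1)$ on each fixed sphere $\{r=R\}$. In the bounded regime, iii) applies to a fixed multiple of $\kappa_1$. In the large regime it applies to a fixed multiple of $f=\kappa_1-\frac12\sqrt k\,r$, because $Lf=O(k)$ by~\eqref{drift}. This proves the upper bounds for $j=1$.

If $[\Gamma(\kappa_i,\kappa_i)]_R\lesssim1$ for all $i<j$, then $[L\kappa_j]_R\lesssim1$ by~\eqref{rec}. So iii) gives the upper bounds for $\kappa_j$, with $R+5$ in place of $R$. The lower bounds are in Lemma~\ref{lem:decay}.
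\end{proof}

\subsection{The bounded regime}

Take $w\in\Omega_3$ and $w'$ with $d(w,w')\leq1$. Let $\gamma$ be a unit speed minimizing geodesic from $w$ to $y$, and put
\[
\pi(v)=(v|y)_w,\qquad p(v)=\frac{G_s(w,v)}{G_s(w,y)},\qquad p'(v)=\frac{G_s(w',v)}{G_s(w',y)}.
\]
The function $\pi$ is $1$-Lipschitz, $0\leq\pi\leq\pi(y)=r(w)$, and $\pi(\gamma(\tau))=\tau$. Approximating the points involved by a tree, one finds $D\geq1$, depending only on $M$, such that for $z=\gamma(\tau)$
\begin{align}
(a|v)_z&\leq D&&\text{if }\pi(a)+D\leq\tau\leq\pi(v)-D,\label{tree1}\\
(w|v)_z+(v|y)_z&\leq D&&\text{if }|\pi(v)-\tau|\leq1.\label{tree2}
\end{align}
The next lemma is a form of the H\"older continuity of the Martin kernel, or strong Ancona inequality, of~\cite{AS,A1,GL}. We prove the version that we need.

\begin{lemma}\label{lem:strong}
We have $|p(v)-p'(v)|\lesssim\e^{-c\pi(v)}p(v)$ for $v\notin B(w,2)$.
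\end{lemma}

\begin{proof}
Let $l\geq2D+4$, $U_i=\{\pi>il\}$ and $z_i=\gamma((i+\frac12)l)$. Consider $i\geq1$ with $y\in U_{i+1}$, and write $z=z_i$. By~\eqref{ancona} and~\eqref{tree1}, with constants independent of $l$,
\begin{equation}\label{split}
G_s(a,v)\asymp G_s(a,z)\,G_s(z,v),\qquad a\notin U_i,\ v\in\overline U_{i+1}.
\end{equation}
Let $O=M\setminus\overline U_{i+1}$. For $a\in O$, let $\omega_a$ be the harmonic measure of $\Ls+s$ in $O$, that is, the law of the exit point of the diffusion weighted by $\e^{-s\cdot\text{(exit time)}}$. It is carried by $\partial U_{i+1}$. Its potential $G_s\omega_a$ equals $G_s(a,\cdot)$ on $U_{i+1}$, and $G_s(a,\cdot)-G_s^O(a,\cdot)$ on $O$. Here the superscript refers to Dirichlet conditions.

We have
\[
G_s\omega_z(z)=\int_0^\infty\e^{-st}(h_t-h_t^O)(z,z)\,dt.
\]
The difference in the integral is at most $h_t(z,z)$. It is also $O(\e^{-cl^2/t})$, by~\eqref{rough} and the parabolic maximum principle, since $B(z,l/2)\subset O$. So $G_s\omega_z(z)\to0$ uniformly as $l\to\infty$. For $a\notin U_i$, \eqref{split} gives $G_s\omega_z(a)\lesssim G_s(a,z)\,G_s\omega_z(z)$. We may therefore fix $l$ so that
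\[
G_s^O(a,z)\geq\tfrac12G_s(a,z),\qquad a\notin U_i.
\]

For a bounded Borel set $S$, the function $a\mapsto\omega_a(S)$ is a nonnegative solution of $\Ls+s$ in $O$. Harnack's inequality on $\overline B(z,1)$ and the minimality of $G_s^O$ give $\omega_a(S)\gtrsim G_s^O(a,z)\,\omega_z(S)$ off $B(z,1)$. Using~\eqref{split} with $v=y$, we find a constant $\eta\in(0,1)$ such that
\begin{equation}\label{minor}
\omega_a\geq\eta\,\frac{G_s(a,y)}{G_s(z,y)}\,\omega_z,\qquad a\notin U_i.
\end{equation}

Set $\nu_1=\delta_w/G_s(w,y)$ and, with the harmonic measures of step $i$,
\[
\nu_{i+1}=\int\omega_a\,d\nu_i(a)-\frac{\eta(1-\eta)^{i-1}}{G_s(z_i,y)}\,\omega_{z_i}.
\]
Define $\nu_i'$ in the same way, starting from $w'$. By~\eqref{minor} and induction, $\nu_i$ and $\nu_i'$ are positive measures carried by $M\setminus U_i$, whose potentials equal $(1-\eta)^{i-1}$ at $y$. Moreover $p-p'=G_s\nu_i-G_s\nu_i'$ on $U_i$. By~\eqref{split}, for $v\in U_{i+1}$ both potentials are comparable to
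\[
(1-\eta)^{i-1}\frac{G_s(z_i,v)}{G_s(z_i,y)}\asymp(1-\eta)^{i-1}p(v).
\]
This proves the lemma where $\pi>2l$. Elsewhere it suffices to note that $p'\asymp p$ off $B(w,2)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key} in the bounded regime]
Here $k\asymp1$, and i) holds because $T\geq0$ and $V\lesssim1$ for $1\leq r\leq R$.

Let $q$ vanish off $\Omega_R$, with $[q]_R\leq1$. The integrals of $|q|$ over unit balls are bounded, so $\int g_s(z,\cdot)^2|q|\,d\mu\lesssim1$ for all $z$, by~\eqref{green}. For an integer $0\leq j\leq r(w)$, let $S_j=\{j\leq\pi<j+1\}\setminus B(w,2)$. By~\eqref{ancona} and~\eqref{tree2},
\[
p(v)\,G_s(v,y)\asymp g_s(\gamma(j),v)^2,\qquad v\in S_j\cap\Omega_R.
\]
Hence each $S_j$ contributes $O(1)$ to $Z|q|(w)$. The ball $B(w,2)$ contributes $O(1)$ to both $Z|q|(w)$ and $Z|q|(w')$, by the definition of $[q]_R$. Summing over $j$ gives ii), and with Lemma~\ref{lem:strong} we get
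\begin{equation}\label{incr}
|Zq(w)-Zq(w')|\lesssim1+\sum_{j\geq0}\e^{-cj}\lesssim1.
\end{equation}

Let $f$ be as in iii), and $q=-\mathbf 1_{\Omega_R}Lf$. Lemma~\ref{lem:max}, applied to $\pm(f-Zq)$, shows that $f-Zq=O(1)$. Thus $|f|\lesssim r$, and by~\eqref{incr} the increments of $f$ at distance at most $1$ are bounded.

Finally, take $w\in\Omega_{R+4}$ and a smooth domain $O$ with $B(w,2)\subset O\subset B(w,3)$. The function $\tilde f=f-f(w)$ is $O(1)$ on $O$, and $L(\tilde f^2)=2\Gamma(f,f)+2\tilde fLf$. The Green kernel of $L$ in $O$ is $G_s^O(w,v)u(v)/u(w)$. Green's formula therefore gives
\[
\int_OG_s^O(w,\cdot)\,\Gamma(f,f)\,d\mu\lesssim\sup_O\tilde f^2+\int_OG_s(w,\cdot)\,|Lf|\,d\mu\lesssim1.
\]
On $B(w,1)$ we have $G_s^O(w,\cdot)\gtrsim1$ and $(G_s-G_s^O)(w,\cdot)\lesssim1$, so the two kernels are comparable there. This proves iii).
\end{proof}

\subsection{The large regime}

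Now $r$ is smooth and convex off $y$. The comparison theorems give $\nabla^2r\geq c(\langle\cdot,\cdot\rangle-dr^2)$, and $0\leq\Delta r\lesssim1$ on $\Omega_1$. We use the doubling of variables of Ishii and Lions~\cite{IL}, with different weights at the two points.

\begin{lemma}\label{lem:two}
Fix $K,R\geq1$ and $\epsilon\in\{0,1\}$, and let $k$ be large. If $f$ is real and smooth on $\Omega_R$, $|f|\leq Kr$, and
\[
\mathcal Nf:=\Delta f-2k\,\partial_rf+\epsilon|\nabla f|^2\quad\text{satisfies}\quad|\mathcal Nf|\leq K\big(k+\sqrt k\,|\nabla f|\big),
\]
then $|\nabla f|\lesssim\sqrt k$ on $\Omega_{R+2}$.
\end{lemma}

\begin{proof}
Fix $w_0\in\Omega_{R+2}$, and let $P=3K(2R+1)\big(\sqrt{1+d(\cdot,w_0)^2}-1\big)$. Its gradient and Laplacian are bounded. Let $\varphi$ be a concave function with $\varphi(0)=0$ and $\varphi'\geq\sqrt k$, to be chosen below. We claim that
\[
\Phi(w,v)=f(w)-f(v)-P(w)-\varphi(d(w,v))\leq0\qquad\text{on }\Omega_R\times\Omega_R.
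\]
Taking $w=w_0$ will then give $|\nabla f(w_0)|\leq\varphi'(0)$.

Suppose the claim is false. Since $f(w)-f(v)\leq2Kr(w)+Kd(w,v)$, the function $\Phi$ tends to $-\infty$ at infinity. It therefore has a positive maximum, at a point $(w,v)$ with $\lambda=d(w,v)>0$. If $w$ or $v$ lay on $\{r=R\}$, we would have $f(w)-f(v)\leq K(2R+\lambda)$. This is at most $\varphi(\lambda)$ if $\lambda\geq1$. It is at most $P(w)$ if $\lambda\leq1$, since then $d(w,w_0)\geq1$. So the maximum is interior. With $e_w=\nabla_wd$ and $e_v=\nabla_vd$,
\[
\nabla f(w)=\varphi'(\lambda)e_w+\nabla P(w),\qquad\nabla f(v)=-\varphi'(\lambda)e_v.
\]

Put $\bar\lambda=\min(\lambda,1)$, $c_w=\langle\nabla r,e_w\rangle$ and $c_v=\langle\nabla r,e_v\rangle$. We can choose $\alpha,\beta>0$, with $\alpha^2,\beta^2\in\{1,1+\bar\lambda\}$, such that
\begin{equation}\label{contr}
\alpha^2c_w+\beta^2c_v\geq c_1\bar\lambda.
\end{equation}
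Indeed, along the geodesic from $v$ to $w$ the derivative $r'$ increases from $-c_v$ to $c_w$, so $c_w+c_v\geq0$. If one of $c_w,c_v$ is at least $1/2$, give it the weight $1+\bar\lambda$ and give the other the weight $1$. Otherwise $|r'|<1/2$ along the whole geodesic, so $r''\geq3c/4$, and $\alpha=\beta=1$ will do.

Let $E_1,\dots,E_n$ be a parallel orthonormal frame along this geodesic, with $E_n$ tangent to it. For $i<n$, the first variation of $d$ in the direction $(\alpha E_i(w),\beta E_i(v))$ vanishes. By the index lemma, the second variation is at most $\int_0^\lambda(\phi'^2+C\phi^2)$ for any $\phi$ with boundary values $\beta$ and $\alpha$. This can be made $O(\bar\lambda)$. If $\lambda\leq1$, take $\phi$ affine and use $|\alpha-\beta|\leq\lambda$. If $\lambda>1$, take $\phi$ supported within $1/2$ of the endpoints. Summing the second derivatives of $\Phi$ in these directions and in the direction $(\alpha E_n,-\beta E_n)$, we get
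\[
\alpha^2\Delta f(w)-\beta^2\Delta f(v)\leq4\varphi''+C\bar\lambda\varphi'+C.
\]
By~\eqref{contr}, the drift terms contribute at most $-2c_1k\bar\lambda\varphi'+Ck$ to $\alpha^2\mathcal Nf(w)-\beta^2\mathcal Nf(v)$. The quadratic terms contribute at most $\bar\lambda\varphi'^2+C\varphi'$. The hypothesis on $\mathcal Nf$ and the bound $k\leq\sqrt k\,\varphi'$ now give
\begin{equation}\label{ode}
0\leq4\varphi''-(2c_1k-C_1-\varphi')\,\bar\lambda\varphi'+C_1\sqrt k\,\varphi',
\end{equation}
where $c_1$ and $C_1$ do not depend on $\varphi$.

Choose
\[
\varphi'(\lambda)=\sqrt k\,\big(1+\e^{C_1(X-\sqrt k\lambda)}\big),\qquad X=C_1/c_1.
\]
For large $k$ we have $C_1+\varphi'\leq c_1k$ and $\sqrt k>X$. Then~\eqref{ode} implies
\[
0\leq4\varphi''+\big(C_1-c_1\sqrt k\,\bar\lambda\big)\sqrt k\,\varphi'.
\]
If $\sqrt k\lambda>X$, both terms are negative. If $\sqrt k\lambda\leq X$, then $4\varphi''\leq-2C_1\sqrt k\,\varphi'$, and the sum is again negative. This contradiction proves the claim.
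\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key} in the large regime]
The heat kernel of $M$ lies between those of a real hyperbolic space and of $\R^n$, at the same distance~\cite[Chapter VIII]{Ch}. By~\cite{DM}, this gives
\[
t^{-n/2}\,\e^{-r^2/4t-C(t+r)}\lesssim h_t\lesssim t^{-n/2}\,\e^{-r^2/4t}.
\]
For $r,k\geq1$, the Euclidean resolvent kernel at $s=k^2$ is comparable to $k^{\frac{n-3}2}r^{-\frac{n-1}2}\e^{-kr}$. Hence, for all $s\geq1$,
\begin{equation}\label{psi}
\psi:=\log u+kr-\tfrac{n-3}2\log k\quad\text{satisfies}\quad|\psi|\lesssim r\quad\text{on }\Omega_1.
\end{equation}
Apply this at $s$ and at $s\mp k^{3/2}$. Since $(k^2\mp k^{3/2})^{1/2}=k\mp\frac12\sqrt k+O(1)$, we obtain $\E\,\e^{\pm k^{3/2}T}\lesssim\e^{\pm\sqrt k\,r/2}$ for $1\leq r\leq R$. This is i).

The equation $\Delta u=k^2u$ reads $\Delta\psi-2k\,\partial_r\psi+|\nabla\psi|^2=k\Delta r$. By Lemma~\ref{lem:two}, $|\nabla\psi|\lesssim\sqrt k$ on $\Omega_3$. This proves~\eqref{drift}, because
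\begin{equation}\label{Lpsi}
L=\Delta-2k\,\partial_r+2\langle\nabla\psi,\nabla\,\cdot\,\rangle.
\end{equation}
In particular $L(m_s-r/k)\geq0$ on $\Omega_3$. Lemma~\ref{lem:max} and i) give $Z1=m_s\lesssim r/k$, whence ii).

If $f$ is as in iii), then $|f|\lesssim r$ by Lemma~\ref{lem:max} and ii). By~\eqref{Lpsi}, Lemma~\ref{lem:two} applies with $\epsilon=0$. So $|\nabla f|\lesssim\sqrt k$ on $\Omega_{R+2}$, and iii) follows.
\end{proof}

\section{Asymptotics and Gaussian bounds}\label{sec:asym}

In this section we prove Theorem~\ref{teo:asym} and the direct part of Theorem~\ref{teo:main}. Both follow from a local limit theorem for $T$.

\begin{proposition}\label{prop:llt}
Assume {\rm(A)} or {\rm(B)}. For large $r$, all $s\in I$ and all $t>0$,
\[
h_t=\frac{\e^{st}G_s}{\sqrt{2\pi}\,\sigma_s}\bigg[\e^{-Y^2/2}+O\bigg(\frac{|Y|}{\sqrt r}+\frac1r\bigg)\bigg],\qquad Y=\frac{t-m_s}{\sigma_s}.
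\]
\end{proposition}

\begin{proof}
Let $R$ be as in Proposition~\ref{prop:cum}, and set $P=\sum_{j=1}^4(i\xi)^j\kappa_j/j!$. If $|\xi|\leq\xi_0$, with $\xi_0$ small, then $\operatorname{Re}P\leq0$ on $\Omega_R$. We claim that
\begin{equation}\label{edge}
|F_\xi-\e^P|\lesssim r|\xi|^5\qquad\text{on }\Omega_R,\quad|\xi|\leq\xi_0.
\end{equation}

On $\{r=R\}$, Proposition~\ref{prop:key} i) shows that $\log F_\xi-\frac i2\xi\sqrt k\,r$ is holomorphic and bounded for $\xi$ in a fixed disc about $0$. There~\eqref{edge} is Taylor's formula. On $\Omega_R$, the terms of degree at most $4$ in $\xi$ cancel by~\eqref{rec}, so that
\[
(L+i\theta)\e^P=\e^Pq,\qquad q=\sum_{\substack{1\leq j,j'\leq4\\ j+j'\geq5}}\frac{(i\xi)^{j+j'}}{j!\,j'!}\,\Gamma(\kappa_j,\kappa_{j'}),\qquad[q]_R\lesssim|\xi|^5.
\]
Let $W=F_\xi-\e^P$ and $f=(|W|^2+\eps^2)^{1/2}$. Then $f$ is bounded. Since $\theta$ is real,
\[
Lf\geq f^{-1}\operatorname{Re}(\overline WLW)\geq-|q|.
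\]
Lemma~\ref{lem:max} and Proposition~\ref{prop:key} ii) give~\eqref{edge} as $\eps\to0$.

The density of $k^{3/2}T$ at $X=k^{3/2}t$ is $\frac1{2\pi}\int\e^{-i\xi X}F_\xi\,d\xi$. By Lemma~\ref{lem:decay}, the range $|\xi|>r^{-5/12}$ contributes $O(\e^{-cr^{1/6}})$. In the remaining range we may replace $F_\xi$ by $\e^P$ at the cost of $O(r^{-3/2})$, by~\eqref{edge}. There $r|\xi|^3\leq1$, so
\[
\e^P=\e^{i\xi\kappa_1-\xi^2\kappa_2/2}\Big(1+\tfrac16(i\xi)^3\kappa_3+O(r\xi^4+r^2\xi^6)\Big).
\]
As $\kappa_2\asymp r$, the density equals
\[
\frac{\e^{-Y^2/2}}{\sqrt{2\pi\kappa_2}}\bigg(1+\frac{\kappa_3}{6\kappa_2^{3/2}}(Y^3-3Y)\bigg)+O(r^{-3/2}).
\]
It remains to recall that $\kappa_2=k^3\sigma_s^2$ and $|\kappa_3|\lesssim r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:asym}]
The relations $k\asymp r/t$ and $\sigma_s^2\asymp t^3/r^2$ follow from Proposition~\ref{prop:cum}. Keep $s$ fixed, take $\eps=\eps_0/k$ as in Lemma~\ref{lem:decay}, and let $(x',t')$ vary in $Q=B(x,\eps)\times(t-\eps^2,t+\eps^2)$.

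The increments of $\kappa_1$ and $\kappa_2$ are bounded. So on $Q$ we have $Y=O(r^{-1/2})$ and $\sigma_s(x',y)=\sigma_s(x,y)(1+O(1/r))$. By Proposition~\ref{prop:llt} and Harnack's inequality,
\[
h_{t'}(x',y)-\frac{\e^{st'}G_s(x',y)}{\sqrt{2\pi}\,\sigma_s(x,y)}=O\bigg(\frac{\e^{st}G_s(x,y)}{r\,\sigma_s(x,y)}\bigg)\qquad\text{on }Q.
\]
The left-hand side solves the heat equation in $(x',t')$. By interior estimates, its derivative $\partial_t^j\nabla^l$ at the center of $Q$ is at most $C\eps^{-2j-l}$ times its supremum. For $l=0$ these estimates hold because the coefficients do not depend on time. For the other stated values of $l$ they are Schauder estimates in harmonic coordinates. This gives~\eqref{asym}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:main}, {\rm(1)$\Rightarrow$(2)}]
Let $I=[-\delta,\delta]$ with $\delta=b_0/2\Lambda^2$, and let $R$ be large. If $1\leq r\leq R$, then $G\asymp m\asymp1$ and $1+(t-m)^2/t\asymp t+1/t$, so~\eqref{rough} suffices. Suppose $r\geq R$, and set $\Psi(s)=st+\log(G_s/G)$. Then
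\[
\Psi(0)=0,\qquad\Psi'(0)=t-m,\qquad\Psi''\asymp r\ \text{ on }I,\qquad m\asymp r.
\]

For the upper bound, choose $s=-c(t-m)/(t+r)$ with $c$ small. Then~\eqref{chernoff} gives
\[
h_t\lesssim r^{-1/2}\,G\,\e^{\Psi(s)}\leq r^{-1/2}\,G\,\e^{-\frac c2(t-m)^2/(t+r)}.
\]
This is enough if $t\geq\eta r$, for any fixed $\eta>0$. Indeed, the factor $(t/r)^{1/2}$ is bounded for $t\leq2m$, and is absorbed by the exponential for $t\geq2m$. If $t<\eta r$ and $\eta$ is small, then $(t-m)^2/t\asymp r^2/t$, and the bound follows from~\eqref{rough} and $G\gtrsim\e^{-Cr}$.

For the lower bound, suppose first that $|t-m|\leq\eta r$, with $\eta$ small. Then $t\asymp r$, and $t=m_s$ for some $s\in I$ with $|s|\lesssim|t-m|/r$. By convexity, $\Psi(s)\geq s(t-m)\geq-C(t-m)^2/t$. Theorem~\ref{teo:asym} gives $h_t\gtrsim t^{-1/2}G\,\e^{\Psi(s)}$, as required. If instead $|t-m|>\eta r$, then $(t-m)^2/t\asymp t+r^2/t$, and we use~\eqref{rough} and $G\lesssim1$.
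\end{proof}

\begin{remark}\label{rem:opt}
Theorem~\ref{teo:asym} is false with $I=(-b,\infty)$. Take a pinched, rotationally symmetric surface whose curvature is $-1$ on a large disc and $-4$ outside a compact set. Its essential spectrum starts at $1$, while $b<1$. So $b$ is an isolated simple eigenvalue, with a normalized eigenfunction $\phi>0$. Fix $x\neq y$ and let $\eps=s+b\to0$. Then $G_s\sim\phi(x)\phi(y)/\eps$, $t=m_s\sim\sigma_s\sim1/\eps$, and $h_t\sim\e^{-bt}\phi(x)\phi(y)$. The ratio of $h_t$ to the main term of~\eqref{asym} tends to $\sqrt{2\pi}/\e\neq1$, however large $r$ is.
\end{remark}

\section{Necessity of hyperbolicity}\label{sec:nec}

Since (2) trivially implies (3), it remains to prove (3)$\Rightarrow$(1). We make a long cycle highly conductive. The heat can then reach a suitable point along two distant routes, and slowing down one of them will contradict the upper bound.

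Assume that $M$ is not Gromov hyperbolic. By~\cite[Proposition 5.1]{HM}, a connected graph which is not hyperbolic contains arbitrarily long $18$-bi-Lipschitz embedded cycles. Apply this to a graph quasi-isometric to $M$. We obtain a constant $K$ and, for arbitrarily large $N$, points $p_i$, $i\in\mathbb Z/N\mathbb Z$, such that
\begin{equation}\label{cycle}
K^{-1}|i-j|-K\leq d(p_i,p_j)\leq K|i-j|,
\end{equation}
where $|i-j|$ is the cyclic distance. Join consecutive points by minimizing geodesics to form a closed curve $H$, and let $d_H=d(\cdot,H)$. Choose a smooth function $a$ with $1\leq a\leq\Lambda$, equal to $\Lambda$ on $\{d_H\leq1\}$ and to $1$ on $\{d_H\geq2\}$. The number $\Lambda\geq2$ will be fixed below. No constant in this section depends on $N$.

Let $G$ be the Green function of $-\Div(a\nabla)$, and set
\begin{gather*}
\ell=-\log\min(G,1),\qquad\ex(x,z,y)=\ell(x,z)+\ell(z,y)-\ell(x,y),\\
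d\nu_{xy}(z)=\frac{G(x,z)\,G(z,y)}{G(x,y)}\,d\vol(z),\qquad d(x,y)\geq1.
\end{gather*}
By~\eqref{green}, $1+\ell\asymp1+d$ and $\ex\geq-C$. As volumes grow at most exponentially, we also have
\begin{equation}\label{ball}
\nu_{xy}(B(z,R))\lesssim\e^{CR-\ex(x,z,y)}\qquad\text{for all }R>0,
\end{equation}
with constants independent of $R$. We write $\zeta(\tau)=\min(\max(\tau,0),1)$.

\begin{lemma}\label{lem:flux}
Let $\chi\colon M\to[0,1]$ be $2$-Lipschitz, equal to $1$ on $B(x,2)$ and to $0$ on $B(y,2)$. Then the $1$-neighborhood of $\operatorname{supp}\nabla\chi$ has $\nu_{xy}$-measure at least $c$.
\end{lemma}

\begin{proof}
Let $u=G(\cdot,y)$ and $v=G(\cdot,x)$. Away from their poles they belong to $W^{1,2}$. Test the equation of $v$ with $\chi u$, test that of $u$ with $\chi v$, and subtract. This gives
\[
G(x,y)=\int a\,\langle u\nabla v-v\nabla u,\nabla\chi\rangle\,d\vol.
\]
Now cover $\operatorname{supp}\nabla\chi$ by small balls with bounded overlap, and apply the Caccioppoli and Harnack inequalities on each.
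\end{proof}

\begin{lemma}\label{lem:slow}
For every $\eps>0$ there is $\Lambda$ such that, for all $i,j$ and $y$,
\[
|\ell(p_i,y)-\ell(p_j,y)|\leq\eps\,d(p_i,p_j)+C.
\]
\end{lemma}

\begin{proof}
In this proof $C_0$ denotes constants independent of $\Lambda$. Let $\gamma$ be an arc of $H$ from $p_i$ to $p_j$ made of $l=|i-j|\geq1$ segments. Let $u=G(\cdot,y)$ and
\[
\chi=\zeta\big(3-d(\cdot,\gamma)\big)\,\zeta\big(d(\cdot,y)-1\big).
\]
A point where $\nabla\chi\neq0$ and $a\neq1$ either lies in $\overline B(y,2)$, or is within $3$ of both $\gamma$ and $H\setminus\gamma$. In the latter case it is within $C_0$ of an endpoint of $\gamma$, by~\eqref{cycle}. Testing the equation of $u$ with $\chi^2/u$, we get
\[
\int a\chi^2|\nabla\log u|^2\leq4\int a|\nabla\chi|^2\leq C_0(l+\Lambda).
\]
On $S=\{d(\cdot,\gamma)\leq1\}\setminus B(y,2)$ we have $a\chi^2=\Lambda$, and $\vol S\leq C_0l$. Hence
\[
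\int_S|\nabla\log u|\leq C_0\big(l\Lambda^{-1/2}+\sqrt l\big)\leq C_0\big(2l\Lambda^{-1/2}+\Lambda^{1/2}\big).
\]

Take a chain of balls of a small fixed radius along $\gamma$; it has bounded overlap by~\eqref{cycle}. Compare the averages of $\ell(\cdot,y)$ over consecutive balls by the Poincar\'e inequality, using $|\nabla\ell|\leq|\nabla\log u|$. Only boundedly many balls come near $B(y,2)$, and $\ell(\cdot,y)$ is bounded on them. With Harnack's inequality at the two ends, we obtain
\[
|\ell(p_i,y)-\ell(p_j,y)|\leq C_0\,l\,\Lambda^{-1/2}+C.
\]
By~\eqref{cycle}, it suffices to take $\Lambda$ large.
\end{proof}

From now on $\eta=\sqrt{b_0}/4$, and $\Lambda$ is given by Lemma~\ref{lem:slow} with $\eps=\eta/2$.

\begin{lemma}\label{lem:cut}
Suppose $0\leq i\leq j\leq i'\leq N$, and let $x=p_0$ and $y=p_j$. Then
\[
\min\{\ex(x,p_i,y),\ex(x,p_{i'},y)\}\leq C_1\log N.
\]
\end{lemma}

\begin{proof}
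The points $p_i,p_{i'}$ divide $H$ into two arcs $H_1\ni x$ and $H_2\ni y$. By~\eqref{cycle}, a point within $R\geq1$ of both arcs is within $CR$ of $\{p_i,p_{i'}\}$. We may therefore assume that $d(x,H_2)\geq5$ and $d(y,H_1)\geq5$, since otherwise the minimum is $O(1)$.

We first show that $\nu_{xy}$ is concentrated near $H$. The function
\[
\phi_y=\min_l\big[\ell(p_l,y)+\eps\,d(\cdot,p_l)\big]
\]
is $\eps$-Lipschitz. By Lemma~\ref{lem:slow}, it equals $\ell(\cdot,y)+O(1)$ on $\{d_H\leq3\}$. Let $u=G(\cdot,y)$, which is harmonic for $\Delta$ on $\{d_H>2\}$, and let
\[
W=\zeta(d_H-2)\,\exp\min(\eta d_H+\phi_y,J),\qquad J>0.
\]
Testing the equation of $u$ with $W^2u$, as in Agmon's method, we find
\[
b_0\int W^2u^2\leq\int|\nabla(Wu)|^2=\int|\nabla W|^2u^2\leq2(\eta+\eps)^2\int W^2u^2+CN.
\]
Since $2(\eta+\eps)^2<b_0/2$, letting $J\to\infty$ gives $\int_{d_H\geq3}\e^{2\eta d_H+2\phi_y}u^2\lesssim N$. The same holds with $x$ in place of $y$. Comparing with a nearest point of $H$, we see that $\phi_x+\phi_y\geq\ell(x,y)-\eta d_H-C$. By Cauchy--Schwarz,
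\begin{equation}\label{stick}
\int_{d_H\geq3}\e^{\eta d_H}\,d\nu_{xy}\lesssim N.
\end{equation}

Now apply Lemma~\ref{lem:flux} to $\chi=\zeta(d(\cdot,H_2)-d(\cdot,H_1))$. It shows that the set where $|d(\cdot,H_1)-d(\cdot,H_2)|\leq3$ has $\nu_{xy}$-measure at least $c$. By~\eqref{stick}, its intersection with $\{d_H\leq C\log N\}$ has measure at least $c/2$ if $C$ is large. This intersection lies within $O(\log N)$ of $\{p_i,p_{i'}\}$, and we conclude by~\eqref{ball}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:main}, {\rm(3)$\Rightarrow$(1)}]
We keep the above construction, assume (3), and seek a contradiction.

\emph{Two routes.} Let $x=p_0$. Call $j\in[0,N]$ \emph{forward} if $\ex(x,p_i,p_j)\leq C_1\log N$ for all $0\leq i\leq j$, and \emph{backward} if the same holds for all $j\leq i\leq N$. By Lemma~\ref{lem:cut}, every index is of at least one type. Clearly $0$ is forward and $N$ is backward. So there is a forward $j$ such that $j+1$ is backward. With $y=p_j$,
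\begin{equation}\label{all}
\ex(x,p_i,y)\lesssim\log N\qquad\text{for all }i.
\end{equation}
Taking $i=[N/2]$ shows that $\ell(x,y)\asymp N$.

The increments of $i\mapsto\ell(x,p_i)$ are bounded. We can therefore pick $p\in\{p_0,\dots,p_j\}$ and $q\in\{p_j,\dots,p_N\}$ such that $\ell(x,p)$ and $\ell(x,q)$ equal $\frac12\ell(x,y)+O(1)$. By~\eqref{all}, $\ell(p,y)$ and $\ell(q,y)$ equal $\frac12\ell(x,y)+O(\log N)$. Thus $p$ and $q$ are at distance $\gtrsim N$ from both $x$ and $y$. They lie on different arcs, so $d(p,q)\gtrsim N$ by~\eqref{cycle}. It follows that
\[
\ex(x,q,p)=\ell(p,q)+O(1)\gtrsim N,\qquad\ex(p,q,y)=\ell(p,q)+O(\log N)\gtrsim N.
\]

Fix a small $\delta>0$. Take a smooth $f$ with $0\leq f\leq1$, equal to $1$ on $B(q,\delta N)$ and supported in $B(q,2\delta N)$. Then, for large $N$,
\begin{equation}\label{routes}
\int f\,d(\nu_{xp}+\nu_{py})\lesssim1,\qquad\int f\,d(\nu_{xq}+\nu_{qy})\gtrsim N.
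\end{equation}
The first bound follows from~\eqref{ball}. For the second, apply Lemma~\ref{lem:flux} to $\nu_{xq}$ and the functions $\zeta(d(\cdot,q)-4i)$, $1\leq i\leq\delta N/4-1$. The resulting sets are disjoint and lie in $B(q,\delta N)$.

\emph{Use of the upper bound.} Let $\rho$ be either $1$ or $1+f$. The operator $-\rho^{-1}\Div(a\nabla)$ is $\Lambda$-elliptic, its Green function is $G$, and by~\eqref{mean} its mean travel time is $m(x,y)=\int\rho\,d\nu_{xy}$. Jensen's inequality gives
\begin{equation}\label{jensen}
G_s\geq G\,\e^{-sm}.
\end{equation}
Taking $s<0$ and using~\eqref{green}, we see that $m\lesssim r$ for $r\geq1$. On the other hand, for $\alpha,\beta>0$,
\[
\int_0^\infty t^{-1/2}\e^{-\alpha t-\beta/t}\,dt=\sqrt{\pi/\alpha}\;\e^{-2\sqrt{\alpha\beta}}.
\]
So (3) implies, for small $|s|$,
\[
G_s(x,y)\lesssim G(x,y)\,\e^{\frac2Cm(x,y)(1-\sqrt{1+Cs})}\leq G(x,y)\,\e^{-s\,m(x,y)+C's^2N}.
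\]
Let $z\in\{p,q\}$. Combine this bound with $G_s(x,z)G_s(z,y)\lesssim G_s(x,y)$ and~\eqref{jensen}. We get
\[
s\big(m(x,y)-m(x,z)-m(z,y)\big)\leq\ex(x,z,y)+C+C's^2N.
\]
Choose $s=\pm N^{-1/2}$, use~\eqref{all}, and subtract the results for the two choices of $\rho$. This yields
\[
\bigg|\int f\,d(\nu_{xy}-\nu_{xz}-\nu_{zy})\bigg|\lesssim\sqrt N\log N,\qquad z\in\{p,q\}.
\]
For large $N$ this contradicts~\eqref{routes}.
\end{proof}

\section{Maximal operators and Ornstein--Uhlenbeck potentials}\label{sec:app}

We end by returning to the two applications considered in~\cite[Section 6]{BS}.

\subsection{Maximal functions of time derivatives}

For $j\in\N$, let
\[
\Hs_jf=\sup_{t>0}\big|t^j\partial_t^j\e^{-t\Ls}f\big|.
\]
On real hyperbolic spaces, Li and Sj\"ogren~\cite{LS} showed that $\Hs_1$ is of weak type $(1,1)$, and that $\Hs_j$ is not for $j\geq2$. The positive result was extended to Damek--Ricci spaces in~\cite{BS}.

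\begin{theorem}
Let $M$ have bounded geometry and a spectral gap, and let $\Ls$ be $\Lambda$-elliptic. Then $\Hs_0$ and $\Hs_1$ are of weak type $(1,1)$. If $M$ is Gromov hyperbolic, then no $\Hs_j$ with $j\geq2$ is of weak type $(1,1)$.
\end{theorem}

\begin{proof}
Let $j\leq1$. By~\eqref{rough}, the part of the kernel in $\{r\leq3\}$ is controlled by a local Hardy--Littlewood maximal operator, which is of weak type $(1,1)$. For $r\geq3$ we have $|t^j\partial_t^jh_t|\lesssim G$. This follows from~\eqref{rough} and~\eqref{green} if $t\geq Cr$ with $C$ large, and from~\eqref{chernoff} with $s=0$ otherwise. It remains to recall why $\Ls^{-1}$ is of weak type $(1,1)$. If $0\leq f\in L^1\cap L^2$, $v=\Ls^{-1}f$ and $v_\alpha=\min(v,\alpha)$, then
\[
b\,\alpha^2\mu\{v>\alpha\}\leq\int\Gamma(v_\alpha,v_\alpha)\,d\mu=\int fv_\alpha\,d\mu\leq\alpha\|f\|_1.
\]

Now let $M$ be hyperbolic and $j\geq2$. Consider the $j$-th forward difference of $t\mapsto h_t(x,y)$ at $t=m$, with step $S\sqrt r$. If the constant $S$ is large, then by Theorem~\ref{teo:main} the term $h_m$ dominates it for large $r$. So its modulus is $\gtrsim G/\sqrt r$. Hence $|\partial_t^jh_t|\gtrsim r^{-(j+1)/2}G$ at some $t\asymp r$. For $f=h_1(\cdot,y)\in L^1$ and $u=G(\cdot,y)$, this gives
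\[
\Hs_jf\gtrsim r^{(j-1)/2}\,u\qquad\text{for large }r.
\]
For small $\alpha$, test $\Ls u=\delta_y$ with $\zeta(u/\alpha-1)$. By the Caccioppoli and Harnack inequalities,
\[
\alpha=\int_{\alpha<u<2\alpha}\Gamma(u,u)\,d\mu\lesssim\alpha^2\mu\{u>c\alpha\}.
\]
Balls have finite measure, so $\liminf_{\alpha\to0}\alpha\,\mu\{\Hs_jf>\alpha\}\geq cR^{(j-1)/2}$ for every large $R$, with $c$ independent of $R$. Thus $\Hs_jf\notin L^{1,\infty}$.
\end{proof}

\subsection{The Ornstein--Uhlenbeck potential}

Let $\Ls=-\Delta$. The Ornstein--Uhlenbeck operator of the measure $h_t(\cdot,y)\vol$ is unitarily equivalent to $\Ls+V_t$, where
\[
V_t=\frac{\partial_th_t}{2h_t}-\frac{|\nabla h_t|^2}{4h_t^2}.
\]
Bruno and Santagati found that on Damek--Ricci spaces $V_t$ grows as it does on $\R^n$, and asked whether a more general fact lies behind this. It does on pinched manifolds.

\begin{corollary}
If $M$ is pinched and $t>0$ is fixed, then $V_t\sim r^2/16t^2$ as $r\to\infty$.
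\end{corollary}

\begin{proof}
For large $r$ we can write $t=m_s$ with $s\geq0$, and then $k\asymp r/t\to\infty$. Proposition~\ref{prop:cum} gives $k\sim r/2t$. By Theorem~\ref{teo:asym} and~\eqref{drift}, $\partial_th_t/h_t\sim k^2$ and $|\nabla h_t|/h_t\sim k$. Hence $V_t\sim k^2/4$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A1} A. Ancona, \emph{Negatively curved manifolds, elliptic operators, and the Martin boundary}, Ann. of Math. 125 (1987), 495--536.

\bibitem{A2} A. Ancona, \emph{Th\'eorie du potentiel sur les graphes et les vari\'et\'es}, Lecture Notes in Math. 1427, Springer, 1990, 1--112.

\bibitem{AS} M. T. Anderson and R. Schoen, \emph{Positive harmonic functions on complete manifolds of negative curvature}, Ann. of Math. 121 (1985), 429--461.

\bibitem{ADY} J.-Ph. Anker, E. Damek and C. Yacoub, \emph{Spherical analysis on harmonic $AN$ groups}, Ann. Scuola Norm. Sup. Pisa 23 (1996), 643--679.

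\bibitem{AJ} J.-Ph. Anker and L. Ji, \emph{Heat kernel and Green function estimates on noncompact symmetric spaces}, Geom. Funct. Anal. 9 (1999), 1035--1091.

\bibitem{Ar} D. G. Aronson, \emph{Bounds for the fundamental solution of a parabolic equation}, Bull. Amer. Math. Soc. 73 (1967), 890--896.

\bibitem{BS} T. Bruno and F. Santagati, \emph{Optimal heat kernel bounds and asymptotics on Damek--Ricci spaces}, arXiv:2210.02066.

\bibitem{Ch} I. Chavel, \emph{Eigenvalues in Riemannian Geometry}, Academic Press, 1984.

\bibitem{CH} X. Chen and A. Hassell, \emph{The heat kernel on asymptotically hyperbolic manifolds}, Comm. Partial Differential Equations 45 (2020), 1031--1071.

\bibitem{Dan} H. E. Daniels, \emph{Saddlepoint approximations in statistics}, Ann. Math. Statist. 25 (1954), 631--650.

\bibitem{Da} E. B. Davies, \emph{Non-Gaussian aspects of heat kernel behaviour}, J. London Math. Soc. 55 (1997), 105--125.

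\bibitem{DM} E. B. Davies and N. Mandouvalos, \emph{Heat kernel bounds on hyperbolic space and Kleinian groups}, Proc. London Math. Soc. 57 (1988), 182--208.

\bibitem{DG} D. Dolgopyat and I. Goldsheid, \emph{Local limit theorems for random walks in a random environment on a strip}, arXiv:1910.12961.

\bibitem{GP} V. Gerasimov and L. Potyagailo, \emph{Characterization of hyperbolic groups via random walks}, arXiv:2507.22005.

\bibitem{GL} S. Gou\"ezel and S. P. Lalley, \emph{Random walks on co-compact Fuchsian groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013), 129--173.

\bibitem{Gr} A. Grigor'yan, \emph{Heat Kernel and Analysis on Manifolds}, Amer. Math. Soc., 2009.

\bibitem{HM} D. Hume and J. M. Mackay, \emph{Poorly connected groups}, Proc. Amer. Math. Soc. 148 (2020), 4653--4664; arXiv:1904.04639.

\bibitem{IL} H. Ishii and P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations 83 (1990), 26--78.

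\bibitem{KL} M. Kemper and J. Lohkamp, \emph{Potential theory on Gromov hyperbolic spaces}, Anal. Geom. Metr. Spaces 10 (2022), 394--431.

\bibitem{La} S. P. Lalley, \emph{Saddle-point approximations and space-time Martin boundary for nearest-neighbor random walk on a homogeneous tree}, J. Theoret. Probab. 4 (1991), 701--723.

\bibitem{Le} F. Ledrappier, \emph{Central limit theorem in negative curvature}, Ann. Probab. 23 (1995), 1219--1233.

\bibitem{LL} F. Ledrappier and S. Lim, \emph{Local limit theorem in negative curvature}, Duke Math. J. 170 (2021), 1585--1681.

\bibitem{LS} H.-Q. Li and P. Sj\"ogren, \emph{Weak type $(1,1)$ bounds for some operators related to the Laplacian with drift on real hyperbolic spaces}, Potential Anal. 46 (2017), 463--484.

\bibitem{LSW} W. Littman, G. Stampacchia and H. F. Weinberger, \emph{Regular points for elliptic equations with discontinuous coefficients}, Ann. Scuola Norm. Sup. Pisa 17 (1963), 43--77.

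\bibitem{N} G. Nadin, \emph{Gaussian estimates for general parabolic operators in dimension 1}, arXiv:2310.01048.

\bibitem{SC1} L. Saloff-Coste, \emph{Uniformly elliptic operators on Riemannian manifolds}, J. Differential Geom. 36 (1992), 417--450.

\bibitem{SC2} L. Saloff-Coste, \emph{Aspects of Sobolev-Type Inequalities}, Cambridge Univ. Press, 2002.

\end{thebibliography}

\end{document}
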